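\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[hmargin=1in,vmargin=.75in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bo}{\boldsymbol{o}}
\newcommand{\bgamma}{\boldsymbol{\gamma}}
\newcommand{\bone}{\boldsymbol{1}}
\newcommand{\BZ}{\boldsymbol{Z}}
\newcommand{\BD}{\boldsymbol{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\FLOW}{\mathrm{FLOW}}
\newcommand{\nz}[1]{\|#1\|_{\ZZ}}

\begin{document}
\title{\bf Can Birds Flock in Equal Numbers? A Constant-Factor Approximation for Balanced $k$-Means and $k$-Median}
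\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Balanced $k$-means asks for the cheapest partition of $N=kn$ points into $k$ clusters of exactly $n$ points each. Li, Li, Ling, Strohmer and Wei proved that the Amini-Levina relaxation solves this problem when the data obey a proximity condition. On arbitrary data that relaxation has an unbounded gap. The known constant-factor algorithms enlarge the clusters, add clusters, or take time exponential in $k$, and the best ratio known for balanced $k$-median without such concessions is ${\cal O}(\log k)$.

We give a deterministic polynomial-time constant-factor approximation for balanced $k$-means and balanced $k$-median. It works in every metric space, for all $k$ and $n$, and it respects both the number and the size of the clusters exactly. In particular, uniform capacitated $k$-median and $k$-means admit constant-factor approximations when there is no spare capacity. The proof reduces clustering to minimum-cost flow with conservation required only modulo one. For this problem we introduce a linear relaxation and show, by contracting a laminar family of small cuts, that its integrality gap is bounded.
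\end{abstract}

\section{Introduction}

Many applications of clustering call for groups of equal size. Given $N=kn$ points in $\RR^m$, \emph{balanced $k$-means} minimizes the total squared distance from the points to their cluster centers, subject to each of the $k$ clusters having exactly $n$ points. The problem is NP-hard~\cite{PAM17}. With distances in place of squared distances it is called balanced $k$-median, or same-size clustering~\cite{BFGPS23}.

Li, Li, Ling, Strohmer and Wei~\cite{LLLSW20} studied balanced $k$-means through the semidefinite relaxation of Amini and Levina~\cite{AminiL18}. They showed that it returns the optimal partition whenever each pair of clusters is separated by a margin that depends on the spreads of these two clusters. Their theorem leaves open what can be done when no such margin exists.

For ordinary $k$-means there is a good answer. Constant-factor approximations need no assumption on the data, and the ratio has recently come down to $3+\ln 2+\epsilon$~\cite{Anand26} and $11/3+\epsilon$~\cite{Byrka26}. The size constraint changes the picture, because a single surplus point may have to travel much farther than the diameter of any cluster. This raises two questions.
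\emph{
\begin{itemize}
\setlength{\itemsep}{-0.3ex}
\item Can balanced $k$-means be approximated within a constant factor in polynomial time on every data set?
\item Which convex relaxation captures the cost of making the sizes exactly equal?
\end{itemize}}
We answer the first question affirmatively, and the proof supplies a relaxation that answers the second.

\subsection{Organization of the paper}
The rest of this section describes the approach and compares the result with earlier work. Section~\ref{sec:prelim} defines the problem and shows why the Amini-Levina relaxation cannot give a worst-case guarantee. Section~\ref{sec:main} states the main theorem and the new relaxation. The proofs occupy Sections~\ref{sec:pf1} and~\ref{sec:pf2}.

\subsection{Equal sizes and flows modulo one}
Let each data point have mass $1/n$. A balanced clustering moves this mass so that every location ends up with an integer amount. We isolate this feature as a problem on graphs.

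Let $(V,E)$ be a complete graph with rational edge lengths $\ell_e>0$ and an arbitrary fixed orientation. A \emph{flow} is a vector $f\in\RR^E$, and $\partial f(v)$ is its net outflow at $v$.

\begin{definition}[\bf Balancing flow]
Let $q\in\mathbb{Q}^V$ have an integer sum. A flow $f$ is \emph{balancing} for $q$ if $q-\partial f\in\ZZ^V$. Its cost is $\sum_e\ell_e|f_e|$, and $\FLOW(q)$ denotes the minimum cost.
\end{definition}

Once the integer vector $q-\partial f$ is fixed, this is an ordinary transportation problem. The difficulty is to choose that vector. A small surplus can be cancelled against a deficit, or it can be pooled with other surpluses to form a whole unit. Pooling leaves remainders, which pose the same problem on a larger scale. There may be many such levels, and a constant-factor algorithm cannot afford to pay the optimum on each.

Our relaxation has one capacity variable $u_e$ for each edge. The rounding repeatedly finds a set with small boundary capacity in which pooling is needed, buys the connections for this pooling, and contracts the set. Two ideas keep the losses from accumulating. First, the purchases are charged only to capacity that is not needed to carry flow from the boundary of the set to its interior. That capacity is never charged again. Second, no flow is fixed until the end. We then verify the cut condition for one global flow, using the fact that a quantity which stays close to the integers and moves in small steps stays close to a single integer.

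\subsection{Comparison to existing guarantees in the literature}

Balanced clustering is the case $kn=N$ of \emph{uniform capacitated clustering}, in which at most $k$ centers serve at most $n$ points each. Whether capacitated $k$-median has a polynomial-time constant-factor approximation is a long-standing open question. To our knowledge, the question was open in the balanced case too, and the best guarantees there were those inherited from the capacitated problem. Table~\ref{tab:comp} lists them.

\begin{table}[ht!]
\caption{Guarantees for balanced clustering. The first four rows concern $k$-median. The two ratios in the fifth row are for $k$-median and $k$-means.}\label{tab:comp}
\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
Authors & Ratio & Concession\\ \hline
Charikar, Guha, Tardos and Shmoys~\cite{CGTS02} & ${\cal O}(1)$ & clusters of size ${\cal O}(n)$\\ \hline
Byrka, Rybicki and Uniyal~\cite{BRU16}; Demirci and Li~\cite{DL16} & ${\cal O}_\epsilon(1)$ & clusters of size $(1+\epsilon)n$\\ \hline
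Li~\cite{Li17} & ${\cal O}_\epsilon(1)$ & $(1+\epsilon)k$ clusters\\ \hline
Tree embeddings, see Adamczyk et al.~\cite{ABMMW19} & ${\cal O}(\log k)$ & none\\ \hline
Cohen-Addad and Li~\cite{CL19} & $3+\epsilon$, $9+\epsilon$ & time exponential in $k$\\ \hline
Cheng, Mo and Ding~\cite{CMD26} & constant & low dimension, $(1+\epsilon)k$ clusters\\ \hline
This paper & ${\cal O}(1)$ & none\\ \hline
\end{tabular}
\end{center}
\end{table}

\paragraph{Existing techniques:}
Running a rounding algorithm inside the ellipsoid method goes back to Carr, Fleischer, Leung and Phillips~\cite{CFLP00}. An, Singh and Svensson~\cite{ASS17} and Li~\cite{Li17} applied it to capacitated problems. Our spreading inequalities are indexed by a partial flow, in the spirit of the partial assignments of~\cite{ASS17}. The greedy choice of separated balls is standard in facility location~\cite{CGTS02,MP03}, and cutting a tree at random depths is the basic step of Klein, Plotkin and Rao~\cite{KPR93}. We use the Steiner forest algorithm of~\cite{AKR95,GW95} as a black box.

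\paragraph{Scope of the result:}
The constant is very large, and the algorithm is not meant for practical use. We also do not settle capacitated clustering with $kn>N$, where one must in addition decide where to leave capacity unused.

\subsection{Notation}
For $t\in\RR$, let $\nz{t}$ be the distance from $t$ to the nearest integer. For a vector $y$ and an index set $X$, let $y(X)=\sum_{v\in X}y_v$. A set $T$ \emph{splits} a set $H$ if both $H\cap T$ and $H\setminus T$ are nonempty. We also use the following symbols.
\begin{center}
\begin{tabular}{ll}
$N$, $k$, $n$ & Numbers of points, of clusters, and of points per cluster\\
$\delta X$ & Set of edges with exactly one end in $X\subseteq V$\\
$u(X,Y)$ & Total capacity $u$ of the edges between disjoint sets $X$ and $Y$\\
$\lag u,\ell\rag$ & Cost $\sum_e u_e\ell_e$ of a capacity vector\\
$|f|$ & Vector with entries $|f_e|$\\
$X\triangle Y$ & Symmetric difference
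\end{tabular}
\end{center}

\section{Balanced $k$-means and the Amini-Levina relaxation}\label{sec:prelim}

Let $\Gamma=\{\bx_l\}_{l=1}^N$, with $N=kn$, lie in a Euclidean space or a finite metric space with distance $\rho$. Fix an integer $p\geq1$, and assume that the numbers $\rho(\bx_l,\bx_s)^p$ are given as rationals. We consider
\begin{equation}\label{eq:opt}
\OPT_p=\min_{\{\Gamma_a\}}\ \min_{\{\bgamma_a\}}\ \sum_{a=1}^k\sum_{l\in\Gamma_a}\rho(\bx_l,\bgamma_a)^p ,
\end{equation}
where $\{\Gamma_a\}_{a=1}^k$ is a partition with $|\Gamma_a|=n$ and the centers $\bgamma_a$ range over the whole space. Balanced $k$-median is the case $p=1$, and balanced $k$-means is the case $p=2$.

For Euclidean data with squared distance matrix $\BD$, the Amini-Levina relaxation is
\begin{equation}\label{eq:al}
\min\ \lag\BZ,\BD\rag\quad\mbox{s.t.}\quad \BZ\succeq0,\quad \BZ\geq0,\quad \BZ\bone_N=\bone_N,\quad \operatorname{diag}(\BZ)=\tfrac1n\bone_N .
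\end{equation}
It is exact under the proximity condition of~\cite{LLLSW20}, but it does not detect divisibility. Let $k=3$, let $n$ be even, and place $M=3n/2$ points at each of two distinct locations. Every balanced partition has a mixed cluster, so $\OPT_2>0$. On the other hand, the block diagonal matrix with two blocks equal to
\[
\frac{M-n}{n(M-1)}\,\boldsymbol{I}_M+\frac{n-1}{n(M-1)}\,\bone_M\bone_M^\top
\]
is feasible for \eqref{eq:al} and has value zero. So no approximation ratio can be proved against \eqref{eq:al}. We need a lower bound that accounts for the number of points in a region modulo $n$.

\section{Approximation guarantees}\label{sec:main}

\subsection{Balanced clustering}\label{sec:cluster}

\begin{theorem}[\bf Main theorem]\label{thm:main}
For every integer $p\geq1$ there are a constant $C_p$ and a deterministic polynomial-time algorithm with the following property. Given $k$ and $N=kn$ points, the algorithm returns a partition into $k$ clusters of exactly $n$ points, together with centers, whose cost in \eqref{eq:opt} is at most $C_p\,\OPT_p$.
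\end{theorem}

The constant does not depend on $k$, $n$, the dimension or the metric. The proof gives $C_1,C_2<10^{12}$, and we have not tried to optimize these values. The theorem extends to the usual model with hard capacities.

\begin{corollary}[\bf Capacitated clustering without spare capacity]\label{cor:cap}
Suppose that the centers must be $k$ distinct members of a given finite set of candidates in the metric space, that each may serve at most $n$ points, and that $N=kn$. This problem has a polynomial-time approximation with ratio $(2C_p^{1/p}+1)^p$.
\end{corollary}

\subsection{Balancing flows and a linear relaxation}\label{sec:flow}

The main theorem is deduced from the following result.

\begin{theorem}[\bf Balancing flows]\label{thm:flow}
A balancing flow of cost at most $C_0\,\FLOW(q)$, where $C_0=2\cdot10^8$, can be found in deterministic polynomial time.
\end{theorem}

Our relaxation minimizes $\lag u,\ell\rag$ over $u\in\RR^E_+$, where $u$ stands for $|f|$. It has two families of linear constraints. The first says that a set must export its surplus or import its deficit.

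\begin{condition}[\bf Cut condition]
For every $X\subseteq V$,
\begin{equation}\label{eq:cut}
u(\delta X)\geq\nz{q(X)} .
\end{equation}
\end{condition}

The second says that thinly spread surpluses must travel before they can form a whole unit. It is stated for an arbitrary partition of $V$ into \emph{blocks}. We identify a set $W$ of blocks with its union, and write $E(W)$ for the set of edges that join two different blocks of $W$.

\begin{condition}[\bf Spreading condition]\label{cond:spread}
Let $W$ be a set of blocks, $g$ a flow, $\sigma\in\{1,-1\}$, and $\mu\in\RR_+^W$, with
\[
q(A)-\partial g(A)\equiv\sigma\mu(A)\pmod 1\qquad\mbox{for all }A\in W.
\]
Let $d'$ be a pseudometric on $W$, and let $\phi:W\to\RR_+$ be $1$-Lipschitz for $d'$, with
\begin{equation}\label{eq:sparse}
\mu\{B\in W: d'(A,B)<\phi(A)\}\leq\tfrac12\qquad\mbox{for all }A\in W.
\end{equation}
For $e\in E(W)$ joining $A$ and $B$, put $\lambda_e=\min\{\max(\phi(A),\phi(B)),\,4d'(A,B)\}$. For all such data,
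\begin{equation}\label{eq:spread}
\sum_{A\in W}\mu(A)\phi(A)\leq4\sum_{e\in E(W)}(u_e+|g_e|)\lambda_e+2\sum_{A\in W}\phi(A)\,(u+|g|)(A,V\setminus W).
\end{equation}
\end{condition}

\begin{proposition}[\bf Validity]\label{prop:valid}
If $u\geq|f^*|$ for a balancing flow $f^*$, then $u$ satisfies \eqref{eq:cut} and \eqref{eq:spread}.
\end{proposition}

\begin{theorem}[\bf Rounding]\label{thm:round}
Given a rational $u\in\RR_+^E$, one can find in polynomial time either an inequality \eqref{eq:cut} or \eqref{eq:spread} that $u$ violates, or a balancing flow of cost at most $5\cdot10^7\lag u,\ell\rag$.
\end{theorem}

In particular, the relaxation has a bounded integrality gap. We never need to solve it exactly.

\section{Proofs for Section~\ref{sec:cluster}}\label{sec:pf1}

In this section we assume Theorem~\ref{thm:flow}. The following lemma is used both here and in Section~\ref{sec:pf2}.

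\begin{lemma}[\bf Greedy selection]\label{lem:net}
Let $r\geq0$ be a function on a finite subset $S_0$ of a pseudometric space. Scan $S_0$ in nondecreasing order of $r$, and select $v$ unless a selected point lies within distance $2r(v)$ of it. Then every $v\in S_0$ is within $2r(v)$ of a selected point. Moreover, a selected point $a$ is the unique nearest selected point for every point within distance $r(a)$ of $a$.
\end{lemma}
\begin{proof}
The first claim is the selection rule. Two selected points $a\neq b$ are at distance more than $2\max(r(a),r(b))$, so the second claim follows from the triangle inequality.
\end{proof}

\subsection{From clusterings to flows}
Let $r(l)$ be the smallest radius for which the closed ball around $\bx_l$ contains at least $n/2$ data points. Apply Lemma~\ref{lem:net} to $\Gamma$. Call the selected points \emph{depots}, and let $V$ be the set of depots. Each point $\bx_l$ \emph{belongs} to a nearest depot $v(l)$. Let $nq_v$ be the number of points that belong to $v$, and give the edge $vw$ the length $\rho(v,w)^p>0$. Then $q(V)=k$, and Lemma~\ref{lem:net} gives $q_v\geq1/2$ for every $v$.

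\begin{lemma}\label{lem:depots}
We have $\sum_l\rho(\bx_l,v(l))^p\leq6^p\,\OPT_p$ and $n\,\FLOW(q)\leq14^p\,\OPT_p$.
\end{lemma}
\begin{proof}
Let $\bo(l)$ be the center of $\bx_l$ in an optimal solution. If its cluster has cost $K$, then at least $n/2$ points of that cluster lie within $(2K/n)^{1/p}$ of the center. Hence $r(l)\leq\rho(\bx_l,\bo(l))+(2K/n)^{1/p}$, and Minkowski's inequality gives $(\sum_l r(l)^p)^{1/p}\leq3\,\OPT_p^{1/p}$. The first bound follows from $\rho(\bx_l,v(l))\leq2r(l)$.

For each $l$, send $1/n$ units from $v(l)$ to a fixed depot nearest to $\bo(l)$. Each optimal cluster delivers one unit to one depot, so this flow is balancing. The distance covered is at most $2\rho(v(l),\bo(l))\leq2\rho(v(l),\bx_l)+2\rho(\bx_l,\bo(l))$. Minkowski's inequality gives the second bound.
\end{proof}

\subsection{From flows to clusterings}
A balancing flow may take more out of a depot than the depot has. It may also route mass along many edges, which is too expensive when $p>1$. The next lemma removes both defects.

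\begin{lemma}\label{lem:realize}
From a balancing flow of cost $L$ one can compute a balanced partition, with depots as centers $\bgamma_a$, such that $\sum_a\sum_{l\in\Gamma_a}\rho(v(l),\bgamma_a)^p\leq5\cdot3^{p-1}nL$.
\end{lemma}
\begin{proof}
If the support of the flow contains a cycle, we can push flow around it in one of the two directions until an edge becomes empty, without increasing the cost. So assume that the support is a forest on $V$, and root its trees. Let $t_v\in[0,1)$ be the fractional part of the sum of $q$ over the subtree of $v$. Then $t_v=0$ at each root. Writing $\ell_v$ for the length of the edge above a non-root $v$, we have $\sum_v\nz{t_v}\ell_v\leq L$.

We process the depots from the leaves upward. After $v$ is processed, the points of its subtree form complete clusters, except for a \emph{bag} $B_v$ of $nt_v$ points held at $v$. We maintain two properties: every point of $B_v$ belongs to $v$ or to a child of $v$, and at least $\min(|B_v|,n/2)$ of them belong to $v$.

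\paragraph{Step One: choosing the bags that move.}
Let $w_1,\dots,w_J$ be the children $w$ of $v$ with $t_w>3/4$, in nonincreasing order of $\ell_w$. Let $j\in\{0,\dots,J\}$ be the largest index with
\begin{equation}\label{eq:prefix}
\sum_{i\leq j}(1-t_{w_i})\leq\frac12+\sum_{i>j}t_{w_i}.
\end{equation}
The bags of $w_1,\dots,w_j$ stay in place. The bags of all other children move up to $v$. Together with the points that belong to $v$, they form the \emph{pool}.

\paragraph{Step Two: distributing the pool.}
By \eqref{eq:prefix} and $q_v\geq1/2$, the pool is large enough to complete the bags that stayed. The number of points left over is congruent to $nt_v$ modulo $n$, so it is at least $nt_v$.

We choose $B_v$ first. We take points that belong to $v$, and if these run out, points that belong to its children. There are enough of them. Indeed, if $U$ points moved up, then at least $\min(U,n/2)$ of them belong to children of $v$, so either the whole pool or at least $n$ of its points are eligible. Next we complete each bag $B_{w_i}$ with $i\leq j$ to a cluster centered at $w_i$. The remaining points form complete clusters centered at $v$.

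\paragraph{Step Three: the cost.}
We count each crossing of an edge by a point at $1/n$ times the length of the edge. The edge above a child $w$ with $t_w\leq3/4$ costs $t_w\ell_w\leq3\nz{t_w}\ell_w$. The edge above $w_i$ with $i\leq j$ costs $\nz{t_{w_i}}\ell_{w_i}$. If $j<J$, then \eqref{eq:prefix} fails for $j+1$, so
\[
\sum_{i\leq j}(1-t_{w_i})>\frac14+\frac34(J-j-1)\geq\frac{J-j}4 .
\]
By the ordering, the remaining edges therefore cost at most $\sum_{i>j}\ell_{w_i}\leq4\sum_{i\leq j}\nz{t_{w_i}}\ell_{w_i}$. The total over all depots is at most $5L$. Each point crosses at most two edges upward and one downward, and $(a+b+c)^p\leq3^{p-1}(a^p+b^p+c^p)$. This gives the stated bound.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:cap}}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:flow} to $q$, and then apply Lemma~\ref{lem:realize}. By Lemma~\ref{lem:depots} and Minkowski's inequality, the theorem holds with
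\[
C_p=\left(6+14\,(5\cdot3^{p-1}C_0)^{1/p}\right)^p.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:cap}]
Let $K^*\geq\OPT_p$ be the capacitated optimum, with centers $\bo_1,\dots,\bo_k$. Let $K\leq C_pK^*$ be the cost of the clustering from Theorem~\ref{thm:main}. View each data point as an edge between its clusters in the two solutions. The resulting bipartite multigraph is $n$-regular, so it is a union of $n$ perfect matchings. One of them, $\pi$, satisfies
\[
n\sum_a\rho(\bgamma_a,\bo_{\pi(a)})^p\leq\big(K^{1/p}+(K^*)^{1/p}\big)^p .
\]
Serving $\Gamma_a$ from $\bo_{\pi(a)}$ thus costs at most $(2K^{1/p}+(K^*)^{1/p})^p$. A minimum-cost matching of our clusters to distinct candidates does at least as well.
\end{proof}

\section{Proofs for Section~\ref{sec:flow}}\label{sec:pf2}

\subsection{Proof of Proposition~\ref{prop:valid}}
The cut condition holds because $u(\delta X)\geq|\partial f^*(X)|$ and $\partial f^*(X)\equiv q(X)\pmod1$.

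For the spreading condition, let $f=\sigma(f^*-g)$ and regard the blocks as the vertices of a multigraph. Then $\partial f(A)\equiv\mu(A)\pmod 1$ for $A\in W$. It suffices to prove \eqref{eq:spread} with $|f|$ in place of $u+|g|$. Cancelling cycles in $E(W)$ without increasing $\sum_e|f_e|\lambda_e$, we may assume that the support of $f$ in $E(W)$ is a forest on $W$.

Give a forest edge $e$ between $A$ and $B$ the weight $\pi_e=\lambda_e/\max(\phi(A),\phi(B))\leq1$, with $\pi_e=1$ if the denominator vanishes. Root each tree and let $D(A)$ be the weighted depth of $A$. Choose $\xi$ uniformly in $[0,1)$, and delete $e$ if $\lfloor D(A)+\xi\rfloor\neq\lfloor D(B)+\xi\rfloor$. This happens with probability $\pi_e$. A surviving edge has $\pi_e<1$, and hence $d'(A,B)=\pi_e\max(\phi(A),\phi(B))/4$.

Let $X$ be a component of the surviving forest, and suppose that the maximum $\phi_X$ of $\phi$ on $X$ is positive. Any two blocks of $X$ are joined inside $X$ by a path of weight less than $2$, so their distance is less than $\phi_X/2$. Hence $\phi\geq\phi_X/2$ on $X$, and $\mu(X)\leq1/2$ by \eqref{eq:sparse}. Since $\partial f(X)\equiv\mu(X)\pmod1$, we get $|f|(\delta X)\geq\mu(X)$. Therefore
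\[
\sum_{A\in X}\mu(A)\phi(A)\leq\phi_X\,|f|(\delta X)\leq2\sum_{A\in X}\phi(A)\,|f|(A,V\setminus X).
\]
This inequality is trivial when $\phi_X=0$. Sum it over the components and take expectations. The edges leaving $W$ give the last term of \eqref{eq:spread}. A forest edge contributes $2\pi_e(\phi(A)+\phi(B))|f_e|\leq4\lambda_e|f_e|$. \qed

\subsection{The contraction procedure}\label{sec:proc}

Fix $u$, and let $\tau=10^{-4}$. Whenever the argument invokes an instance of \eqref{eq:cut} or \eqref{eq:spread}, the algorithm checks that instance and returns it if it fails. We may thus reason as if all the invoked instances hold.

The procedure works in rounds. Before round $i$ it holds the following objects:
\begin{itemize}
\setlength{\itemsep}{-0.3ex}
\item a partition of $V$ into blocks, each with a distinguished vertex called its \emph{anchor};
\item a vector $y$ with $y-q\in\ZZ^V$ and $|y(A)|\leq1/2$ for every current block $A$;
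\item vertex sets $H_1,\dots,H_{i-1}$, each of which will be connected at the end.
\end{itemize}
Initially the blocks are singletons, and $y_v$ is $q_v$ minus a nearest integer. Let $d$ be the shortest-path pseudometric on $V$ for the lengths $\ell$, where moving between two vertices of the same $H_j$, $j<i$, is free. The distance between two blocks is the distance between their anchors. We always use the cut condition in the form
\begin{equation}\label{eq:small}
|y(X)|\leq\tfrac12\quad\Longrightarrow\quad|y(X)|\leq u(\delta X).
\end{equation}

\paragraph{Step One: cancelling.}
Find a flow $g$ with $|g|\leq8u$ that minimizes $\sum_A|y(A)-\partial g(A)|$, the sum being over the blocks. If the minimum is zero, the procedure stops.

Otherwise, let $V^+$ consist of the blocks that can be reached from a block with $y(A)>\partial g(A)$ along edges that are not saturated in the direction of travel. Let $V^-$ consist of the other blocks. By minimality, $y-\partial g$ is nonnegative on every block of $V^+$. It is nonpositive on every block of $V^-$, and each edge $e$ between the two sides carries $8u_e$ from $V^+$ to $V^-$. Reset $g$ to zero on these edges, and put $\mu(A)=|y(A)-\partial g(A)|$ for the new $g$. Then $\mu\neq0$, and
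\begin{equation}\label{eq:mu}
y(A)-\partial g(A)=\pm\mu(A),\qquad\mu(A)\geq8u(A,V^\mp)\qquad\mbox{for }A\in V^\pm .
\end{equation}

\begin{lemma}\label{lem:gap}
If $S$ is a set of blocks with $u(\delta S)\leq\tau$ and $\mu(S)<1/4$, then $\mu(S)\leq11\,u(\delta S)$.
\end{lemma}
\begin{proof}
Let $W$ be $S\cap V^+$ or $S\cap V^-$, and put $\eta=u(W,V\setminus S)$. Since $g$ vanishes between $V^+$ and $V^-$, the numbers $|y(W)|$ and $\mu(W)$ differ by at most $8\eta$. So $|y(W)|\leq1/2$. By \eqref{eq:small} and \eqref{eq:mu},
\[
\mu(W)-8\eta\leq u(\delta W)\leq\mu(W)/8+\eta .
\]
Thus $\mu(W)\leq11\eta$. Add the two cases.
\end{proof}

\paragraph{Step Two: choosing hubs.}
We maintain a set $S$ of blocks with $u(\delta S)\leq\tau$ and $\mu(S)\geq1/4$. We start with all the blocks, which is allowed by Lemma~\ref{lem:gap} because $\mu\neq0$.

For $A\in S$, let $r(A)$ be the smallest radius with $\mu\{B\in S:d(A,B)\leq r(A)\}\geq1/4$. The function $r$ is $1$-Lipschitz on $S$. Let $R$ be the largest number with $\mu\{A\in S:r(A)\geq R\}\geq1/4$, and define
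\[
\phi=\min(r,R),\qquad\Lambda=\sum_{A\in S}\mu(A)\phi(A),\qquad Z=\{A\in S:r(A)\leq2R\}.
\]
The choice of $R$ gives
\begin{equation}\label{eq:R}
R\leq4\Lambda,\qquad\mu\{A\in S:r(A)>R\}<\tfrac14 .
\end{equation}
Apply Lemma~\ref{lem:net} to $\{A\in S:r(A)\leq R\}$. Call the selected blocks \emph{hubs}, and let $H$ be the set of their anchors. We have
\begin{equation}\label{eq:near}
d(A,H)\leq4\phi(A)\leq4R\qquad\mbox{for }A\in Z.
\end{equation}
If $r(A)\leq R$, this follows from Lemma~\ref{lem:net}. Otherwise $\phi(A)=R$. By \eqref{eq:R}, the ball of radius $r(A)\leq2R$ around $A$ contains a block $B\in S$ with $r(B)\leq R$, and $d(B,H)\leq2R$.

For each $A\in Z$ that is not a hub, draw a tentative \emph{link} of capacity $\mu(A)$ from its anchor to the anchor of a nearest hub. Let $h\in\RR^E_+$ record these capacities. Using minimum cuts, test whether $S$ can be divided into two sets of blocks $X$ and $X'$, both containing hubs, with
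\[
(u+h)(X,X')<\tau/2 .
\]
Suppose it can, and name the parts so that $u(X,V\setminus S)\leq\tau/2$. Then $u(\delta X)\leq\tau$. Take a hub $A\in X$. All other blocks of $S$ within distance $r(A)$ of $A$ lie in $Z$, and they are linked to $A$ by Lemma~\ref{lem:net}. Hence $\mu(X)\geq1/4-\tau/2>11\tau$, and Lemma~\ref{lem:gap} gives $\mu(X)\geq1/4$. We replace $S$ by $X$, discard the hubs and links, and repeat Step Two with the same $\mu$. Since $S$ shrinks, after at most $|V|$ repetitions no such division exists.

\paragraph{Step Three: linking the boundary.}
Among the sets of blocks $S'$ with $Z\subseteq S'\subseteq S$, choose one that minimizes $u(\delta S')$. Then $u(\delta S')\leq\tau$. For every set of blocks $P\subseteq S'\setminus Z$, comparing $S'$ with $S'\setminus P$ gives $u(P,V\setminus S')\leq u(P,S'\setminus P)$.

By the max-flow min-cut theorem, there is therefore a weighted system of paths, on the blocks of $S'$, that carries $u(A,V\setminus S')$ from each $A\in S'$ to $Z$ and has edge loads $\kappa_e\leq u_e$. We end each path at its first block in $Z$. Let $b(A)$ be the total weight of the paths that end at $A\in Z$, so that $b(Z)\leq\tau$. Raise the capacity of the link at $A$ to $\mu(A)+b(A)$. Let $h_i\in\RR^E_+$ record the resulting links, and put $H_i=H$.

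\paragraph{Step Four: contracting.}
Merge the blocks of $S'$ into one block $A_i$, and call them its \emph{children}. Choose any $a_i\in H_i$ as the anchor of $A_i$. Subtract from $y_{a_i}$ an integer nearest to $y(A_i)$. This ends the round, and the flow $g$ is discarded.

\subsection{Properties of one round}

\begin{lemma}\label{lem:round}
Round $i$ has the following properties, where $y$ is the vector before Step Four.
\begin{enumerate}
\item $u(\delta A_i)\leq\tau$, and $A_i$ has at least two children.
\item If a union $X$ of blocks present before the round splits $H_i$, then $(u+h_i)(\delta X)\geq\tau/2$.
\item Let $P$ be a union of children of $A_i$ that are not hubs, and let $\beta=(u+h_i)(P,A_i\setminus P)$. Then $u(P,V\setminus A_i)\leq\beta$ and $|y(P)|\leq16\beta+1/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
The bound on $u(\delta A_i)$ was noted in Step Three. The set $Z$ contains the ball of radius $r(A)$ around any hub $A$, so $\mu(S')\geq1/4$. If $S'$ were a single block, \eqref{eq:small} would give $\mu(S')\leq|y(S')|+8\tau\leq9\tau$. This proves the first part. The second part is the exit condition of Step Two.

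For the third part, every path of Step Three that starts in $P$ either leaves $P$ or ends in $P\cap Z$. Hence $u(P,V\setminus A_i)\leq u(P,A_i\setminus P)+b(P\cap Z)\leq\beta$. Also $\mu(P\setminus Z)<1/4$ by \eqref{eq:R}. Therefore
\[
|y(P)|\leq8u(\delta P)+\mu(P)\leq8u(P,A_i\setminus P)+8\beta+h_i(P,A_i\setminus P)+\tfrac14\leq16\beta+\tfrac14.\qedhere
\]
\end{proof}

Let $d_e$ be the current distance between the blocks that contain the two ends of $e$, and define the potential
\[
\Psi=\sum_{e\in E}u_ed_e .
\]
Initially $\Psi\leq\lag u,\ell\rag$. The \emph{price} of a link is its capacity times the distance between its ends, measured at the start of its round.

\begin{lemma}\label{lem:price}
The total price of the links of a round is at most $2000$ times the decrease of $\Psi$ in that round.
\end{lemma}
\begin{proof}
By \eqref{eq:near} and \eqref{eq:R}, the total price is at most $4\Lambda+4\tau R\leq5\Lambda$. We show that $\Psi$ decreases by at least $\Lambda/400$.

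\paragraph{Step One: a lower bound on the capacity near $Z$.}
On $S$, define
\[
\psi=\max(2R-r,0),\qquad d'(A,B)=\min\{d(A,B),\ \psi(A)+\psi(B)\}.
\]
Since $\psi$ is nonnegative and $1$-Lipschitz for $d$, the function $d'$ is a pseudometric. The function $\phi$ is $1$-Lipschitz for $d'$, because it is $1$-Lipschitz for $d$ and $0\leq R-\phi\leq\psi$. If $d'(A,B)<\phi(A)$, then $d(A,B)<r(A)$ or $r(B)>R$. Each of these two sets of blocks $B$ has $\mu$-mass less than $1/4$, so \eqref{eq:sparse} holds.

Define $\lambda_e$ for all $e\in E(S)$ as in Condition~\ref{cond:spread}. Apply \eqref{eq:spread} to $W=S\cap V^+$ with $\sigma=1$ and to $W=S\cap V^-$ with $\sigma=-1$, and add. On edges between $V^+$ and $V^-$ we use $g=0$ and \eqref{eq:mu}. On all other edges we use $u+|g|\leq9u$. This gives
\[
\Lambda\leq36\sum_{e\in E(S)}u_e\lambda_e+\frac{\Lambda}{4}+18\tau R .
\]
Since $18\tau R\leq72\tau\Lambda$, we conclude that
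\begin{equation}\label{eq:vol}
\sum_{e\in E(S)}u_e\lambda_e\geq\Lambda/50 .
\end{equation}

\paragraph{Step Two: the paths use little of this capacity.}
We have $\lambda_e\leq\min(R,4d_e)$, and $\lambda_e=0$ unless $e$ has an end in $Z$. An edge of $E(S)$ with an end in $Z$ lies in $E(S')$ or in $\delta S'$. Each path of Step Three of the procedure contains at most one edge with an end in $Z$, and the paths have total weight at most $\tau$. With $\Delta=\sum_{e\in E(S')}(u_e-\kappa_e)d_e$, it follows that
\begin{equation}\label{eq:spare}
\sum_{e\in E(S)}u_e\lambda_e\leq4\Delta+2\tau R .
\end{equation}

\paragraph{Step Three: the change of the potential.}
After the round, the edges of $E(S')$ have $d_e=0$. Moving inside $H_i$ becomes free, so for an edge from $A\in S'$ to $V\setminus S'$ the value $d_e$ grows by at most $d(A,H)$. No other $d_e$ grows. Following the paths and using \eqref{eq:near}, we see that the total growth is at most
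\[
\sum_{A\in S'}u(A,V\setminus S')\,d(A,H)\leq\sum_{e\in E(S')}\kappa_ed_e+4\tau R .
\]
By \eqref{eq:vol}, \eqref{eq:spare} and \eqref{eq:R}, the potential therefore decreases by at least
\[
\Delta-4\tau R\geq\frac{\Lambda}{200}-\frac92\tau R\geq\Big(\frac1{200}-18\tau\Big)\Lambda\geq\frac{\Lambda}{400}.\qedhere
\]
\end{proof}

By Lemma~\ref{lem:round}, the procedure stops after $s<|V|$ complete rounds. By Lemma~\ref{lem:price}, all links together have price at most $2000\lag u,\ell\rag$.

\subsection{The cut condition for the final vector}

From now on $y$ is the final vector, $c_i=u+h_1+\dots+h_i$, and $c=c_s$. The stopping rule gives
\begin{equation}\label{eq:stop}
|y(X)|\leq8u(\delta X)\qquad\mbox{for every union $X$ of final blocks.}
\end{equation}
In particular $y(V)=0$. Call $T\subseteq V$ \emph{$i$-admissible} if it splits none of $H_1,\dots,H_i$, and \emph{admissible} if it is $s$-admissible. Our goal is the following bound, which does not depend on the depth of the contractions.

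\begin{proposition}\label{prop:cuts}
Every admissible $T$ satisfies $|y(T)|\leq2536\,c(\delta T)$.
\end{proposition}

In this subsection a \emph{block} is a singleton or any of $A_1,\dots,A_s$. These sets form a laminar family. A new anchor is always the anchor of a child. So from round $i$ onward, no vertex of $A_i$ other than $a_i$ is ever chosen as an anchor, and after round $i$ no other vertex of $A_i$ is the anchor of a current block. This has two consequences.
\begin{itemize}
\item Each set $H_j$, and the pair of ends of each link, is contained in $A_i$, is disjoint from $A_i$, or meets $A_i$ only in $a_i$. No link of a round $j>i$ has both ends in $A_i$.
\item The entries of $y$ on $A_i\setminus\{a_i\}$ do not change in round $i$ or later. Hence the third part of Lemma~\ref{lem:round} holds for the final $y$.
\end{itemize}

For a block $A$ and a set $T$, let $Q_A(T)$ be the set of vertices of $A$ that $T$ separates from the anchor of $A$. Put
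\[
\gamma_A(T)=c\big(Q_A(T),\,A\setminus Q_A(T)\big).
\]
This is the capacity of the part of $\delta T$ that lies inside $A$. \emph{Straightening} $T$ at $A$ means replacing it by $T\triangle Q_A(T)$, which puts all of $A$ on the side of its anchor. By the first consequence above, no link joins $Q_A(T)$ to $V\setminus A$. For the same reason, if $T$ does not split $H_j$, then neither $Q_A(T)$ nor $T\triangle Q_A(T)$ does.

\begin{lemma}\label{lem:straight}
Let $T$ be $i$-admissible, and write $A=A_i$, $Q=Q_A(T)$ and $\gamma=\gamma_A(T)$. Let $P$ be the union of the children of $A$ whose anchors lie in $Q$. Then
\[
u(Q,V\setminus A)\leq\min(\gamma,\tau)\qquad\mbox{and}\qquad|y(P)|\leq16\gamma+\tfrac14 .
\]
Consequently $c(\delta Q)\leq2\gamma$, and for every $j\geq i$,
\begin{equation}\label{eq:mono}
c_j\big(\delta(T\triangle Q)\big)\leq c_j(\delta T)-\gamma+\min(\gamma,\tau).
\end{equation}
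\end{lemma}
\begin{proof}
We use induction on $i$. The set $P$ arises from $Q$ by straightening at each child $B$ in turn. Straightening at $B$ removes capacity $\gamma_B(T)$ from the cut inside $B$. The only other edges it affects go from $Q_B(T)$ to $V\setminus B$. Their capacity is at most $\gamma_B(T)$, by induction or trivially if $B$ is a singleton. So these operations increase neither $c(X,A\setminus X)$ nor $c(X,A\setminus X)-u(X,V\setminus A)$, where $X$ is the current set. With $\beta=c(P,A\setminus P)=(u+h_i)(P,A\setminus P)$, we obtain
\[
\beta\leq\gamma,\qquad\beta-u(P,V\setminus A)\leq\gamma-u(Q,V\setminus A).
\]
Since $T$ does not split $H_i$, the set $P$ contains no hub. Lemma~\ref{lem:round} now gives $u(Q,V\setminus A)\leq\gamma$ and the bound on $y(P)$. It also gives $u(Q,V\setminus A)\leq u(\delta A)\leq\tau$. The last two claims follow because $\delta Q$ consists of the edges of $\delta T$ inside $A$ and the edges from $Q$ to $V\setminus A$.
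\end{proof}

Put $T_0=T$, and let $T_i$ be $T_{i-1}$ straightened at $A_i$. Then $T_i$ is the union of those blocks present after round $i$ whose anchors lie in $T$. Passing from $T_{i-1}$ to $T_i$ changes $y(T_i)$ by an amount that Lemma~\ref{lem:straight} controls, but we cannot afford to add these changes over all rounds. For small cuts, integrality prevents them from accumulating.

\begin{lemma}\label{lem:thin}
If $T$ is admissible and $c(\delta T)\leq4\tau$, then $|y(T)|\leq c(\delta T)$.
\end{lemma}
\begin{proof}
Every $T_i$ is admissible, and $c(\delta T_i)\leq4\tau$ by \eqref{eq:mono}. The set $T_{i-1}$ splits no child of $A_i$, so $P=Q$ when Lemma~\ref{lem:straight} is applied to it. The set $Q$ lies entirely inside or entirely outside $T_{i-1}$. Hence
\[
|y(T_{i-1})-y(T_i)|\leq64\tau+\tfrac14 .
\]
We show $|y(T_i)|\leq u(\delta T_i)$ by downward induction. For $i=s$, \eqref{eq:stop} gives $|y(T_s)|\leq32\tau$, so \eqref{eq:small} applies. If the claim holds for $i$, then $|y(T_{i-1})|\leq68\tau+1/4<1/2$, and \eqref{eq:small} applies again. The case $i=0$ proves the lemma.
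\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:cuts}]
We use induction on the number of blocks that $T$ splits. If a block $B$ has $\gamma_B(T)<2\tau$, then Lemmas~\ref{lem:straight} and~\ref{lem:thin} give
\begin{equation}\label{eq:child}
|y(Q_B(T))|\leq2\gamma_B(T).
\end{equation}

Suppose first that $\gamma_B(T)<2\tau$ for every block. We get $T_s$ from $T$ by straightening at the final blocks. These are disjoint, so their values $\gamma_B(T)$ sum to at most $c(\delta T)$. By \eqref{eq:stop}, \eqref{eq:mono} and \eqref{eq:child},
\[
|y(T)|\leq|y(T_s)|+2c(\delta T)\leq10\,c(\delta T).
\]

Otherwise, let $A$ be an inclusion-minimal block with $\gamma=\gamma_A(T)\geq2\tau$. Define $Q$ and $P$ as in Lemma~\ref{lem:straight}. The children $B$ of $A$ satisfy \eqref{eq:child}, and their values $\gamma_B(T)$ sum to at most $\gamma$. Hence
\[
|y(Q)|\leq|y(P)|+2\gamma\leq18\gamma+\tfrac14\leq1268\gamma .
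\]
The set $T'=T\triangle Q$ is admissible. It does not split $A$, and it splits no block that $T$ does not split. By \eqref{eq:mono}, $c(\delta T')\leq c(\delta T)-\gamma/2$. The induction hypothesis now yields
\[
|y(T)|\leq|y(T')|+|y(Q)|\leq2536\big(c(\delta T)-\gamma/2\big)+1268\gamma=2536\,c(\delta T).\qedhere
\]
\end{proof}

This proof is constructive. For a given $T$, it takes at most $s$ inductive steps and invokes \eqref{eq:small} on polynomially many explicit sets. So from an admissible $T$ that violates Proposition~\ref{prop:cuts}, we can find a violated cut inequality in polynomial time.

\subsection{Proof of Theorem~\ref{thm:round}}

We need the following guarantee for Steiner forests.

\begin{theorem}[\bf Agrawal, Klein and Ravi~\cite{AKR95}; Goemans and Williamson~\cite{GW95}]\label{thm:gw}
Given $H_1,\dots,H_s\subseteq V$, one can find in polynomial time a forest $F$ in which each $H_i$ is connected, such that $\ell(F)\leq2\lag\xi,\ell\rag$ for every $\xi\in\RR^E_+$ that has $\xi(\delta T)\geq1$ whenever $T$ splits some $H_i$.
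\end{theorem}

Run the procedure of Section~\ref{sec:proc}. Replace each link of round $i$ by a shortest route between its ends, for the pseudometric at the start of that round. Such a route consists of edges and of free moves inside sets $H_j$ with $j<i$. Add the capacity of the link to each of these edges, and let $\widehat c$ be $u$ plus all the additions. By Lemma~\ref{lem:price},
\[
\lag\widehat c,\ell\rag\leq2001\lag u,\ell\rag .
\]
If $T$ is $(i-1)$-admissible, then no free move on a route of the first $i$ rounds crosses $T$. Hence $\widehat c(\delta T)\geq c_i(\delta T)$.

Suppose that $T$ is not admissible, and let $H_i$ be the first set it splits. Then $T_{i-1}$ also splits $H_i$. By \eqref{eq:mono} and the second part of Lemma~\ref{lem:round},
\[
\widehat c(\delta T)\geq c_i(\delta T)\geq c_i(\delta T_{i-1})\geq\tau/2 .
\]
Theorem~\ref{thm:gw}, with $\xi=2\widehat c/\tau$, therefore gives a forest $F$ that connects every $H_i$ and has $\ell(F)\leq(4/\tau)\lag\widehat c,\ell\rag$.

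Now look for a flow $f$ with $\partial f=y$ and $|f_e|\leq2536\,\widehat c_e$ for $e\notin F$, with no bound on the edges of $F$. If there is none, a minimum cut computation yields a set $T$ with $\delta T\cap F=\emptyset$ and $|y(T)|>2536\,\widehat c(\delta T)$. This set is admissible and violates Proposition~\ref{prop:cuts}, so we obtain a violated cut inequality.

If $f$ exists, it is balancing because $q-y\in\ZZ^V$. For each $e\in F$, subtract a nearest integer from $f_e$. The flow remains balancing, and its cost is at most
\[
2536\lag\widehat c,\ell\rag+\tfrac12\ell(F)\leq(2536+20000)\cdot2001\,\lag u,\ell\rag\leq5\cdot10^7\lag u,\ell\rag .
\]
The algorithm solves polynomially many flow, cut and shortest-path problems. Their data have polynomial encoding length, since $u$ is never modified and $y$ changes only by integers of size at most $|V|$. \qed

\subsection{Proof of Theorem~\ref{thm:flow}}

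If $q\in\ZZ^V$, return the zero flow. Otherwise $\FLOW(q)$ lies between $\min_e\ell_e\cdot\max_v\nz{q_v}>0$ and $\sum_e\ell_e$. So a list of polynomially many powers of two contains a value $L$ with $2\,\FLOW(q)\leq L<4\,\FLOW(q)$.

Let $f^*$ be an optimal balancing flow. Then $|f^*|\leq1/2$, since entries may be reduced modulo one. For the value $L$ above, the convex set
\[
{\cal K}=\{u\in[0,1]^E:\ u\geq|f^*|,\ \lag u,\ell\rag\leq L\}
\]
contains a cube of side $\zeta=\min\{1/2,\ L/(2\sum_e\ell_e)\}$.

Run the central-cut ellipsoid method~\cite[Section~3.2]{GLS88} from a ball that contains $[0,1]^E$. At a query point $u$, first test $u\in[0,1]^E$ and $\lag u,\ell\rag\leq L$, and then call Theorem~\ref{thm:round}. By Proposition~\ref{prop:valid}, every violated inequality found in this way is valid on ${\cal K}$. If all queries were answered by such inequalities, the method would enclose ${\cal K}$ in an ellipsoid of volume less than $\zeta^{|E|}$ after polynomially many steps, which is impossible. Hence one of these queries returns a balancing flow, of cost at most
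\[
5\cdot10^7L\leq2\cdot10^8\,\FLOW(q).
\]
We run this number of steps for every $L$ in the list and output the cheapest flow found. \qed

\end{document}
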